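\documentclass{article}
\usepackage{amssymb,amsmath,amsthm,mathrsfs}

\def\R{\mathbb R}
\def\T{\mathbb T}
\def\U{\mathscr U}
\def\d{\mathrm d}
\def\e{\mathrm e}
\def\g{\mathfrak g}
\def\k{\mathfrak k}
\def\aa{\mathfrak a}
\def\mm{\mathfrak m}
\def\ad{\operatorname{ad}}
\def\Ad{\operatorname{Ad}}
\def\supp{\operatorname{supp}}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Assumption}[Theorem]{Assumption}
\numberwithin{equation}{section}

\begin{document}

\title{Spectral analysis of time changes\\ for parabolic homogeneous flows}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider homogeneous flows on compact quotients of arbitrary Lie groups, with a
generator that is not semisimple modulo the radical and with a polynomial rate of
ergodicity. We prove that all smooth time changes outside an explicit closed subspace
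of infinite codimension have countable Lebesgue spectrum. For ergodic flows of zero
entropy on irreducible semisimple quotients, with Diophantine elliptic part, we prove
that every smooth time change has countable Lebesgue spectrum in the orthocomplement
of its eigenfunctions. This carries the stability question of A. Katok and J.-P.
Thouvenot to flows whose shear has no sign. The proof uses the square function
estimate for the cone.
\end{abstract}

\textbf{2020 Mathematics Subject Classification:} 37A30, 37A17, 37C10, 42B25.

\smallskip
\textbf{Keywords:} Homogeneous flow, time change, Lebesgue spectrum, square function.

\section{Introduction}

This paper asks how far the stability of the Lebesgue spectrum under time changes, now
established for horocycle flows, extends among homogeneous flows.

Let $M=\Gamma\backslash G$ be a compact quotient of a connected Lie group by a lattice,
let $W$ be an element of the Lie algebra $\g$, and let $\phi_t(x):=x\exp(tW)$. A smooth
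function $\alpha>0$ defines a time change, the flow of $\alpha^{-1}W$. The spectrum of
$\phi$ itself is known from representation theory \cite{Par53,BM81}. For horocycle
flows, A. Katok and J.-P. Thouvenot conjectured that smooth time changes keep the
countable Lebesgue spectrum \cite[Conj.~6.8]{KT06}. Mixing had been proved by A. G.
Kushnirenko \cite{Kus74} and B. Marcus \cite{Mar77}. R. Tiedra de Aldecoa \cite{Tie12}
obtained absolute continuity under Kushnirenko's condition from a Mourre estimate, and
G. Forni and C. Ulcigrai \cite{FU12} obtained Lebesgue spectral type without that
condition. B. Fayad, G. Forni and A. Kanigowski \cite{FFK21} determined the
multiplicity and so settled the conjecture. L. Simonelli \cite{Sim18} proved absolute
continuity results for time changes of unipotent flows on semisimple quotients and for
certain circle extensions of horocycle flows.

These proofs use an element $Y$ with $[Y,W]=W$, which produces a linear shear of
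definite sign. A general flow of zero entropy has no such element. On a semisimple
quotient one has $W=U+E$, with $U$ nilpotent and $E$ elliptic, and the available
relation is $[Y,W]=W-E$. The simplest example of this structure is the twisted
horocycle flow of \cite{FFT16}, whose time changes are the special flows over the
horocycle map. If $\alpha$ varies along $E$, the ergodic integrals of $E\alpha$
typically fluctuate like $t^{1/2}$. They create a shear of size $t^{3/2}$ which changes
sign and overwhelms the linear one. We know of no earlier proof even of mixing in this
situation. Shear produced by such fluctuations has been studied for nilflows
\cite{AFU11,AFRU21,FK20}, and it is pointed out in \cite{FK20} that it is too weak for
the method of square integrable correlations.

Our results are as follows. Suppose that $W$ is not semisimple modulo the radical and
that ergodic averages converge in $L^2$ at a polynomial rate. We single out an element
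$Z$ commuting with $W$. \emph{If $Z\alpha$ is not an $L^2$-coboundary, then the time
change has countable Lebesgue spectrum in the orthocomplement of the constants.} Either
the excluded $\alpha$ form a closed subspace of infinite codimension, or $Z\in\R W$ and
the conclusion holds for all $\alpha$ (Theorem \ref{thm_abstract}). This applies to
every non-semisimple $W$ on an irreducible semisimple quotient. If moreover $W=U+E$
with $E$ Diophantine, for instance periodic, then \emph{no smooth time change has
singular continuous spectrum, and its continuous spectrum is countable Lebesgue}
(Theorem \ref{thm_main}). We do not decide whether an excluded time change of a mixing
flow can have nonzero eigenvalues, and we do not treat semisimple generators.

The proof does not estimate the correlations of a fixed observable. At each dyadic
time scale we remove a small subset of $M$, after which the phase
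$\int_0^t\alpha\circ\phi_u\,\d u$ has no stationary point. To find that subset we need
to know that ergodic integrals have thin level sets. This comes from harmonic
analysis. Along a Jordan chain of length three of $\ad W$, ergodic integrals behave
like solutions of the wave equation in dimension $2+1$. The square function estimate
of L. Guth, H. Wang and R. Zhang \cite{GWZ20} then bounds their fourth moment by an
\emph{absolute} constant times the squared variance, and this uniformity lets us treat
all smooth functions. We also borrow the frequency shell argument of \cite{GWZ20} and
the idea of mean porosity \cite{KR97}. Our test for infinite multiplicity is a variant
of the one in \cite{FFK21}.

Section \ref{Sec_Fourier} contains the tools from Fourier analysis. In Section
\ref{Sec_integrals} we study the ergodic integrals of a general homogeneous flow, and
in Section \ref{Sec_abstract} the spectrum of its time changes. Section
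\ref{Sec_semisimple} applies the results to semisimple quotients.

\section{Fourier methods}\label{Sec_Fourier}

The letters $C,c$ denote positive constants which may change from line to line, and
$\langle t\rangle:=1+|t|$. The spectrum of a function on $\R^d$ is the support of its
Fourier transform. A dyadic number is a power of $2$.

Let $\{\U(s)\}_{s\in\R}$ be a strongly continuous unitary group in a separable Hilbert
space. Let $\nu_{F,F'}$ be the complex measure with
$\widehat\nu_{F,F'}(s):=\int\e^{is\lambda}\d\nu_{F,F'}=\langle\U(s)F,F'\rangle$. We call
a bounded set $\mathcal F$ of vectors \emph{regular} on an open set
$\mathcal O\subset\R$ if for each $\varphi\in C^\infty_{\rm c}(\mathcal O)$ there are a
summable sequence $(\varepsilon_J)$ and an integer $J_0$ with the following property.
For $J\ge J_0$ and $F,F'\in\mathcal F$ there are vectors $F_J,F_J'$ with
$\|F-F_J\|+\|F'-F_J'\|\le\varepsilon_J$ and
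$$
\big|\widehat{\varphi\nu}_{F_J,F_J'}(s)\big|\le2^{-2J}
\quad\hbox{for }2^{J-1}\le|s|\le2^{J+1}.
$$

\begin{Lemma}\label{lem_criterion}
Let $\mathcal F$ be regular on $\mathcal O$.
\begin{enumerate}
\item[(a)] The measures $\nu_{F,F'}$, $F,F'\in\mathcal F$, are absolutely continuous on
$\mathcal O$.
\item[(b)] Let $c_*\in L^\infty(\R)$ be nonzero with compact support. Suppose that for
each $n$ there is a sequence of $n$-tuples $F_1,\dots,F_n\in\mathcal F$ along which
$\widehat\nu_{F_i,F_j}\to\delta_{ij}c_*$ in $L^1_{\rm loc}$. Then the absolutely
continuous spectrum has infinite multiplicity at almost every point of $\mathcal O$.
\end{enumerate}
\end{Lemma}

\begin{proof}
Let $\Pi_J$ multiply Fourier transforms by $\zeta(2^{-J}s)$, where
$\zeta\in C_{\rm c}^\infty(-2,2)$ equals $1$ on $[-1,1]$. Let $\mathcal I$ be a bounded
open interval containing $\supp\varphi$. The kernels of the $\Pi_J$ are bounded in
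$L^1$, and $\nu_{F,F'}$ has total variation at most $\|F\|\|F'\|$. Hence
$$
\big\|(\Pi_J-\Pi_{J-1})(\varphi\nu_{F,F'})\big\|_{L^1(\mathcal I)}
\le C(\varepsilon_J+2^{-J}).
$$
So $\Pi_J(\varphi\nu_{F,F'})$ converges in $L^1(\mathcal I)$, uniformly in
$F,F'\in\mathcal F$. This gives (a).

In (b), write $c_*=\widehat\varrho$. The function $\varrho$ is entire and nonzero. For
fixed $J$, $\Pi_J(\varphi\nu_{F_i,F_j})$ tends uniformly to
$\delta_{ij}\Pi_J(\varphi\varrho)$. Thus the densities of $\varphi\nu_{F_i,F_j}$ tend to
$\delta_{ij}\varphi\varrho$ in $L^1$, and almost everywhere along a subsequence. At
almost every point where $\varphi\ne0$, the matrix of densities is therefore eventually
invertible, and the multiplicity is at least $n$.
\end{proof}

Put $\gamma(u):=(1,u,u^2)$. A \emph{wave family} with parameters $\Lambda\ge2$ and
$\rho>0$ consists of Schwartz functions $f_I$ on $\R^3$, indexed by the dyadic intervals
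$I\subset[0,1]$, such that $f_I$ is the sum of the functions of the two halves of $I$,
and the spectrum of $f_I$ lies within distance $\rho$ of
$$
\big\{\xi\gamma(u):\Lambda^{-1}\le|\xi|\le\Lambda,\ u\in I\big\}.
$$
For dyadic $n\ge1$ we set $Q_n:=\sum_{|I|=1/n}|f_I|^2$. After a linear change of
variables, the result of \cite[Thm.~1.1]{GWZ20} reads as follows.

\begin{Theorem}[Guth, Wang and Zhang]\label{thm_GWZ}
If the spectrum of $f_I$ lies within distance $n^{-2}$ of
$\{\xi\gamma(u):\frac12\le\xi\le2,\ u\in I\}$ for each $I$ of length $1/n$, then
$\|\sum_{|I|=1/n}f_I\|_4^4\le C_\epsilon n^\epsilon\|Q_n\|_2^2$ for every $\epsilon>0$.
\end{Theorem}

\begin{Lemma}\label{lem_cone}
Let $(f_I)$ be a wave family. If $n\le n'$ are dyadic and $\rho\le(\Lambda n')^{-4}$,
then
\begin{align}
\|f_{[0,1]}\|_4^4&\le C\Lambda^Cn^{1/8}\|Q_n\|_2^2,\label{eq_sq}\\
\|Q_n-Q_{n'}\|_2^2&\le C\Lambda^C\sum_{|I|\le1/n}|I|^{-1/2}\|f_I\|_4^4.\label{eq_shell}
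\end{align}
If $\Lambda=2$, $\delta$ is a small dyadic number and $\rho\le\delta^{11}$, then, with
$Q_I:=\sum_{I'\subset I,\,|I'|=\delta^2}|f_{I'}|^2$,
\begin{equation}\label{eq_besov}
\sum_I|I|^{-3/4}\|f_I\|_4^4\le C\sum_{|I|\ge\delta}|I|^{-3/4}\|Q_I\|_2^2
+2\sum_{|I|<\delta}|I|^{-3/4}\|f_I\|_4^4.
\end{equation}
All the constants are absolute.
\end{Lemma}

\begin{proof}
For \eqref{eq_sq}, split the frequencies $\eta=(\eta_0,\eta_1,\eta_2)$ smoothly according
to the sign and the dyadic size of $\eta_0$. Apply Theorem \ref{thm_GWZ} to each of the
$O(\log\Lambda)$ pieces, and use Minkowski's inequality.

For \eqref{eq_shell}, put $\lambda_0:=n'^{-2}$ and
$q_\eta(v):=\eta_2-2v\eta_1+v^2\eta_0$, so that $q_{\gamma(u)}(v)=(u-v)^2$. Let
$\lambda\in[\lambda_0,1/n)$ be dyadic, and expand $Q_n$ in products
$f_I\overline{f_{I'}}$ with $|I|=|I'|=\lambda$. The spectrum of such a product meets
$\{|\eta|<2\lambda\}$ only if $\operatorname{dist}(I,I')\le C\Lambda\lambda$. In that case
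every $\eta$ in the spectrum satisfies $|q_\eta|\le C\Lambda^3\lambda^2$ on $I$. If
$|\eta|\ge\lambda$, the quadratic polynomial $q_\eta$ is so small only on a set of measure
$C\Lambda^C\lambda^{1/2}$. Each $\eta$ with $\lambda\le|\eta|<2\lambda$ therefore lies in
at most $C\Lambda^C\lambda^{-1/2}$ spectra. By Plancherel's theorem, this shell
contributes at most $C\Lambda^C\lambda^{-1/2}\sum_{|I|=\lambda}\|f_I\|_4^4$ to
$\|Q_n\|_2^2$. The same argument, with $\lambda=1/n$ and $I=I'$, covers the region
$|\eta|\ge1/n$. The function $Q_{n'}$ is treated likewise.

On $\{|\eta|<\lambda_0\}$, only $C\Lambda^2n'$ products with $|I|=|I'|=\lambda_0$
contribute to $Q_n-Q_{n'}$, namely nearby pairs on opposite sides of a multiple of
$1/n'$. Since $n'=\lambda_0^{-1/2}$, the Cauchy--Schwarz inequality finishes the proof of
\eqref{eq_shell}.

For $I=[v,v+|I|]$ with $|I|\ge\delta$, the linear map sending $\gamma(v+|I|u)$ to
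$\gamma(u)$ has norm at most $C\delta^{-2}$. After this change of variables,
\eqref{eq_sq} and \eqref{eq_shell} with $n'=|I|\delta^{-2}$ give
$$
\|f_I\|_4^4\le Cn^{1/8}\Big(\|Q_I\|_2^2
+\sum_{I'\subset I,\ |I'|\le|I|/n}\big(|I|/|I'|\big)^{1/2}\|f_{I'}\|_4^4\Big).
$$
Multiply by $|I|^{-3/4}$ and sum over $|I|\ge\delta$. On the right, $\|f_{I'}\|_4^4$ gets
a coefficient at most $Cn^{-1/8}|I'|^{-3/4}$. We fix $n$ with $Cn^{-1/8}\le1/2$ and
absorb the terms with $|I'|\ge\delta$.
\end{proof}

We also use Azuma's inequality in the following form, obtained by applying it in each
residue class modulo $q$. Let $(\mathcal F_j)$ be a filtration, let $j$ run over $n\ge q$
consecutive integers, and let $\xi_j\in[0,1]$ be $\mathcal F_{j+q}$-measurable. Then
\begin{equation}\label{eq_azuma}
\mathbb P\Big(\sum_j\xi_j<\sum_j\mathbb E[\xi_j|\mathcal F_j]-\epsilon n\Big)
\le q\,\e^{-c\epsilon^2n/q}.
\end{equation}

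\section{Ergodic integrals for abstract flows}\label{Sec_integrals}

Let $M=\Gamma\backslash G$ and $\phi$ be as in the introduction, and let $\mu$ be the
invariant probability measure. Elements of $\g$ are viewed as vector fields on $M$. We
write $S_Ih:=\int_Ih\circ\phi_u\,\d u$ and $S_th:=\int_0^th\circ\phi_u\,\d u$. Let
$\mathfrak r$ be the radical of $\g$. Let $\k$ be the subalgebra spanned by the generalised
eigenspaces of $\ad W$ with purely imaginary eigenvalues, so that $\k=\g$ when the entropy
is zero. We denote by $\|h\|_m$ the supremum norm of $h$ and of its derivatives of order at
most $m$ along $\k$. Then $\|h\circ\phi_t\|_m\le C\langle t\rangle^C\|h\|_m$. The norms of
$L^p(M,\mu)$ are written $\|\cdot\|_{L^p}$.

\begin{Assumption}[Flow]\label{ass_flow}
\begin{enumerate}
\item[(i)] The image of $W$ in $\g/\mathfrak r$ is not a semisimple element.
\item[(ii)] There are $m\ge1$ and $C,c>0$ such that
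$\|L^{-1}S_Lh-\int h\,\d\mu\|_{L^2}\le CL^{-c}\|h\|_m$ for all $h\in C^\infty(M)$ and
$L\ge1$.
\end{enumerate}
\end{Assumption}

This assumption is in force throughout Sections \ref{Sec_integrals} and
\ref{Sec_abstract}.

\begin{Lemma}\label{lem_chain}
There are $Z,Y,A\in\k$ with $Z\ne0$, and $c_0\in\R$, such that
\begin{equation}\label{eq_chain}
[A,W]=2Y,\quad[Y,W]=Z,\quad[Z,W]=0,\quad[Y,Z]=c_0Z.
\end{equation}
\end{Lemma}

\begin{proof}
Let $D:=[\,\cdot\,,W]$. Apply the Jacobson--Morozov theorem in $\g/\mathfrak r$, inside the
centraliser of the semisimple part of $W$. It shows that $D^2\ne0$ on the generalised
kernel of $D$. So $\mathfrak z:=\ker D\cap\operatorname{im}D^2$ is nonzero. For
$Z\in\mathfrak z$ choose $A$ linearly in $Z$ with $D^2A=2Z$, and put $Y:=DA/2$. Then
$D^2[A,Y]=2[Y,Z]$ and $D[Y,Z]=0$. Thus $Z\mapsto[Y,Z]$ is a quadratic map of $\mathfrak z$
into itself. We conclude as in \cite{KY79}. Either this map vanishes at some $Z\ne0$, or it
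induces an even map of the unit sphere, which has even degree and hence a fixed point.
\end{proof}

We fix any triple satisfying \eqref{eq_chain}. By Jacobson's lemma $\ad Z$ is nilpotent,
so $\Ad(\exp zZ)$ is polynomial in $z$. The flow $\phi_u$ commutes with $Z$ and carries
\begin{equation}\label{eq_push}
Y\mapsto Y+uZ,\qquad A\mapsto A+2uY+u^2Z.
\end{equation}
For $\varphi\in C_{\rm c}^\infty(\R)$, the operator $\varphi(-iZ)$ is a convolution along
the flow of $Z$. It preserves $C^\infty(M)$ and commutes with $S_I$. We set
$|h|:=\|Zh\|_{L^2}+\sum_{j\le2}\|Y^jh\|_{L^2}$.

\begin{Lemma}\label{lem_L2}
Let $h,h'\in C^\infty(M)$.
\begin{enumerate}
\item[(a)] One has
$|\langle(Zh)\circ\phi_t,Zh'\rangle|\le C\langle t\rangle^{-2}|h||h'|$. In particular,
$\|S_IZh\|_{L^2}\le C|I|^{1/2}|h|$.
\item[(b)] With $\sigma(Zh)^2:=\int_\R\langle(Zh)\circ\phi_t,Zh\rangle\,\d t$, one has
$$
\|S_LZh\|_{L^2}^2=L\,\sigma(Zh)^2+O\big(\|h\|_{m+2}^2\big).
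$$
So $\sigma(Zh)=0$ if and only if $Zh=Wv$ for some $v\in L^2$, and one can then take
$\|v\|_{L^2}\le C\|h\|_{m+2}$.
\item[(c)] If $\sigma(Zh)>0$, then $\sigma(Z^kh)>0$ for all $k\ge1$.
\end{enumerate}
\end{Lemma}

\begin{proof}
By \eqref{eq_push} and the invariance of $\mu$,
$$
t\langle(Zh)\circ\phi_t,h'\rangle
=-\langle(Yh)\circ\phi_t,h'\rangle-\langle h\circ\phi_t,Yh'\rangle.
$$
Use this twice, together with $YZ=Z(Y+c_0)$. It follows that
$t^2\langle(Zh)\circ\phi_t,Zh'\rangle$ is a linear combination of the terms
$\langle(Y^ih)\circ\phi_t,Y^jh'\rangle$ with $1\le i+j\le2$. This gives (a).

In each of these terms one function has mean zero. So for $h'=h$ its integral over $[0,L]$
is $O(L^{1-c}\|h\|_{m+2}^2)$. By partial integration,
$\int\min(|t|,L)\langle(Zh)\circ\phi_t,Zh\rangle\,\d t=O(\|h\|_{m+2}^2)$, which is the formula
in (b). A function with bounded integrals in $L^2$ is an $L^2$-coboundary.

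For (c), let $\varphi\in C^\infty_{\rm c}(\R)$ equal $1$ near $0$, and put
$h_N:=\varphi(-iZ/N)h$. The spectral theorem gives
$\sigma(Z(h-h_N))\le CN^{1-k}\sigma(Z^kh)$. The commutator of $Y$ with $\varphi(-iZ/N)$ is
an operator of the same form, with symbol $c_0\xi\varphi'(\xi)$. Hence $|h_N|$ is bounded.
Since $Zh_N\to0$ in $L^2$ as $N\to0$, (a) and dominated convergence give
$\sigma(Zh_N)\to0$. So $\sigma(Z^kh)=0$ implies $\sigma(Zh)=0$.
\end{proof}

If $\|S_Ih\|_{L^2}\le b|I|^{1/2}$ for all $I$, the Rademacher--Menshov argument gives, for
$L\ge2$,
\begin{equation}\label{eq_RM}
\Big\|\sup_{I\subset[-L,L]}|S_Ih|\Big\|_{L^2}\le Cb\,L^{1/2}\log L+2\|h\|_0.
\end{equation}

We now attach waves to ergodic integrals. Given $h$, a scale $\ell\ge1$, an interval
$I\subset[0,1]$ and $p\in\R^3$, we set
\begin{align*}
\Theta_I(p;x)&:=\ell^{1/2}\int_Ih\big(\phi_{\ell u}(x)\exp(p\cdot\gamma(u)Z)\big)\,\d u,\\
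x_p&:=x\exp\big(p_0Z+p_1Y/\ell+p_2A/\ell^2\big).
\end{align*}
Thus $\Theta_I(0;x)=\ell^{-1/2}S_{\ell I}h(x)$. By \eqref{eq_push},
$\phi_{\ell u}(x_p)=\phi_{\ell u}(x)\exp(p\cdot\gamma(u)Z+X)$ with $X\in\k$ and
$|X|\le C|p|/\ell$. Since $\Ad(\exp zZ)$ is polynomial, the waves are almost stationary:
\begin{equation}\label{eq_stat}
\big|\Theta_I(p+p';x)-\Theta_I(p';x_p)\big|
\le C\|h\|_1\langle p\rangle^C\langle p'\rangle^C\ell^{-1/2}|I|.
\end{equation}
Note that $x\mapsto x_p$ preserves $\mu$.

Call $h$ \emph{$\Lambda$-bounded} if $h=Zh_1$ with $\|h_1\|_{m+2}\le\Lambda$, and if each
function $z\mapsto h(x\exp zZ)$ has its spectrum in $\{\Lambda^{-1}\le|\xi|\le\Lambda\}$.
Fix a real Schwartz function $\psi\ne0$ on $\R^3$ with spectrum in the unit ball. If $h$ is
$\Lambda$-bounded, the functions $\psi(\rho p)\Theta_I(p;x)$ form a wave family with
parameters $\Lambda,\rho$. For dyadic $\ell'\le\ell$ we put
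$q_{\ell,\ell'}:=\ell^{-1}\sum_I|S_Ih|^2$, the sum running over the dyadic intervals
$I\subset[0,\ell]$ of length $\ell'$.

\begin{Lemma}\label{lem_L4}
Let $h$ be $\Lambda$-bounded, and let $\ell,\ell_1$ be dyadic. Then
\begin{enumerate}
\item[(a)] $\|S_\ell h\|_{L^4}^4\le C\Lambda^C\ell^2$,
\item[(b)] $\|q_{\ell,\ell_1}-\sigma(h)^2\|_{L^2}
\le C\Lambda^C\big((\ell_1/\ell)^{1/4}+\ell^{-c}\big)$ if $\ell^{1/2}\le\ell_1\le\ell$.
\end{enumerate}
\end{Lemma}

\begin{proof}
Let $\kappa:=1+\sup_{\ell'\le\ell}\ell'^{-2}\|S_{\ell'}h\|_{L^4}^4$, with $\ell'$ dyadic. For
$n\le n'\le\ell^\epsilon$, apply \eqref{eq_sq} and \eqref{eq_shell} to
$\psi(\rho p)\Theta_I(p;x)$ with $\rho=(\Lambda n')^{-4}$, and integrate over $x$. If
$\epsilon$ is small, the error in \eqref{eq_stat} is at most $C\Lambda^C\ell^{-1/4}|I|$ in the
resulting weighted means. We obtain
\begin{align}
\ell^{-2}\|S_\ell h\|_{L^4}^4&\le C\Lambda^Cn^{1/8}\big(\|q_{\ell,\ell/n}\|_{L^2}^2+1\big),
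\label{eq_a}\\
\|q_{\ell,\ell/n}-q_{\ell,\ell/n'}\|_{L^2}&\le C\Lambda^Cn^{-1/4}\kappa^{1/2}.\label{eq_b}
\end{align}
Now $q_{\ell,\ell'}-q_{\ell,\ell'/2}$ is an average of translates of
$q_{n\ell',\ell'}-q_{n\ell',\ell'/2}$ whenever $n\ell'\le\ell$. Use \eqref{eq_b} at the scale
$n\ell'$, with $n'=2n$ and $n$ comparable to $\min(\ell/\ell',\ell'^\epsilon)$, and sum over
$\ell'$. For $C\le\ell_2\le\ell_1\le\ell$ this gives
\begin{equation}\label{eq_tele}
\|q_{\ell,\ell_1}-q_{\ell,\ell_2}\|_{L^2}
\le C\Lambda^C\kappa^{1/2}\big((\ell_1/\ell)^{1/4}+\ell_2^{-\epsilon/4}\big).
\end{equation}
Insert this in \eqref{eq_a} with $\ell_1=\ell/n$, and use
$q_{\ell,\ell_2}\le C\Lambda^2\ell_2$. Choosing first $n$ and then $\ell_2$ as large powers of
$\Lambda$, we get $\ell^{-2}\|S_\ell h\|_{L^4}^4\le C\Lambda^C+\kappa/2$ for
$\ell\ge C\Lambda^C$. For smaller $\ell$ this bound is trivial. Hence $\kappa\le C\Lambda^C$,
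which is (a).

For (b), use \eqref{eq_tele} with $\ell_2$ a small power of $\ell$. For $0\le v\le\ell_2$,
composing with $\phi_v$ changes each $S_Ih$ by at most $C\Lambda\ell_2$, and so changes
$q_{\ell,\ell_1}$ by at most $C\Lambda^C\ell^{-c}$ in $L^2$. The average of
$q_{\ell,\ell_2}\circ\phi_v$ over these $v$ is $\ell^{-1}S_\ell(\ell_2^{-1}|S_{\ell_2}h|^2)$. By
Assumption \ref{ass_flow}(ii) and Lemma \ref{lem_L2}(b), it is within $C\Lambda^C\ell^{-c}$ of
$\sigma(h)^2$ in $L^2$.
\end{proof}

In the rest of this section $\alpha$ is a real smooth function with $\sigma(Z\alpha)>0$,
$K\ge2$ is an integer, and
$$
g:=Z^K\alpha/\sigma(Z^K\alpha).
$$
For a large integer $J$ we set
$$
T:=2^J,\qquad r:=12\lceil\sqrt J\,\rceil,\qquad R:=2^r,\qquad\delta:=R^{-1/12}.
$$
We write $a\lessapprox b$ for $a\le CJ^Cb$. The constants here may depend on $\alpha$ and
$K$, whereas constants called absolute do not.

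Take a dyadic partition of unity $\sum_N\varphi(\xi/N)=1$, with $\varphi\ge0$ even and
supported in $\frac12\le|\xi|\le2$. Put $g^N:=\varphi(-iZ/N)g$, and let $g_J$ be the sum of
the $g^N$ with $J^{-100}\le N\le J^{100}$. These $g^N$, and $g_J$, are $\Lambda$-bounded with
$\Lambda\lessapprox1$. The spectral theorem and Lemma \ref{lem_L2}, applied to
$Z^{K\pm1}\alpha$, give
\begin{equation}\label{eq_trunc}
\sum_N\sigma(g^N)^2\le1,\qquad\|S_I(g-g_J)\|_{L^2}\le CJ^{-100}|I|^{1/2}.
\end{equation}
Let $\ell\in[T^{1/2},T]$ be dyadic, and form the waves $\Theta_I$ with $h=g_J$. For a dyadic
number $\theta<1/2$ we define
$$
\aa(p;x):=\min\Big\{1,\ \inf_{0\le u\le\theta,\ 1-\theta\le u'\le1}
|\Theta_{[u,u']}(p;x)|\Big\},\qquad\aa(x):=\aa(0;x).
$$
The next lemma says that $\aa$ is bounded below on average along short orbits of $A$.

\begin{Lemma}\label{lem_active}
There are absolute constants $\theta,c_1>0$ such that the following holds for large $J$. Let
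$\mathcal V\subset[-R,R]$ consist of $R$ points at mutual distance at least $1$, and let
$\mm:=R^{-1}\sum_{v\in\mathcal V}\aa\circ\phi_{v\ell}$. Then
\begin{enumerate}
\item[(a)] $R^{-4}\int_0^{R^4}\mm\big(x\exp(aA/\ell^2)\big)\,\d a\ge c_1$ outside a set of $x$
of measure $R^{-c}$,
\item[(b)] $\|\mm(\,\cdot\,\exp(aA/\ell^2))-\mm\|_{L^1}\le R^{-1}$ for $|a|\le R^{-4}$.
\end{enumerate}
\end{Lemma}

\begin{proof}
Let $w$ be the probability density on $\R^3$ proportional to $\psi(p/R)^4$. In the first two
steps we discard sets of $x$ of measure $R^{-c}$.

\emph{Step 1: fourth moments.} Let $\mathcal N(p):=\sum_I|I|^{-3/4}|\Theta_I(p)|^4$, the sum
being over dyadic $I\subset[0,1]$, and let
$Q_I(p):=\sum_{I'\subset I,\,|I'|=\delta^2}|\Theta_{I'}(p)|^2$. A superscript $N$ indicates
that $g_J$ is replaced by $g^N$. By Lemma \ref{lem_L4} and \eqref{eq_stat}, we have with respect
to $\mu\otimes w$
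$$
\mathbb E\sum_{|I|<\delta}|I|^{-3/4}|\Theta^N_I|^4\lessapprox\delta^{1/4},\qquad
\mathbb E\big|Q^N_I-|I|\sigma(g^N)^2\big|^2\lessapprox\delta^{1/2}|I|^2\quad(|I|\ge\delta).
$$
After a dilation by $N$, the functions $\psi(p/R)\Theta^N_I(p)$ form a wave family with
$\Lambda=2$ and $\rho\le\delta^{11}$. So \eqref{eq_besov} and Markov's inequality give
$\int\mathcal N^Nw\le C\sigma(g^N)^4+\delta^{1/8}$, with $C$ absolute. The Littlewood--Paley
inequality in the variable $p_0$, Minkowski's inequality and \eqref{eq_trunc} now yield
$$
\Big(\int\mathcal Nw\Big)^{1/2}\le C\sum_N\Big(\int\mathcal N^Nw\Big)^{1/2}\le C_1,
$$
with $C_1$ absolute.

\emph{Step 2: a lower bound.} Expand $|\Theta_{[0,1]}|^2-Q_{[0,1]}$ in products
$\Theta_I\overline{\Theta_{I'}}$ with $|I|=|I'|=\delta^4$. The spectrum of $w$ lies in a ball of
radius $4/R$. So only $\lessapprox\delta^{-2}$ products, located near multiples of $\delta^2$,
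have a nonzero integral against $w$. Each has mean modulus $\lessapprox\delta^4$. Lemma
\ref{lem_L4}(b) applies to $g_J$, and $\sigma(g_J)\to1$. Hence $\int|\Theta_{[0,1]}|^2w\ge1/2$.

By the Paley--Zygmund and Markov inequalities, the event
$\{|\Theta_{[0,1]}|\ge1/2,\ \mathcal N\le C_2\}$ has $w$-probability bounded below by an
absolute constant, for some absolute $C_2$. On this event, dyadic chaining gives
$|\Theta_I|\le C|I|^{3/16}$ for all intervals $I$. So $\aa(p;x)\ge1/4$ on it, if $\theta$ is a
small absolute constant. Thus $\bar\aa(x):=\int\aa(p;x)w(p)\,\d p\ge2c_1$, with $c_1$ absolute.

\emph{Step 3: from balls to lines.} Put $d_v:=(v^2,2v,1)$. By \eqref{eq_push},
\begin{equation}\label{eq_line}
\phi_{v\ell}\big(x\exp(aA/\ell^2)\big)=(\phi_{v\ell}x)_{ad_v}.
\end{equation}
Let $u_v(p;x)$ be the average over $a\in[0,R^4]$ of $(\aa-w*\aa)(p+ad_v;x)$. The corresponding
Fourier multiplier is bounded by
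$$
C\min\big(1,R|\eta|\big)\min\big(1,R^{-4}|\eta\cdot d_v|^{-1}\big).
$$
By Lagrange interpolation, $|\eta\cdot d_v|\ge cR^{-2}|\eta|$ for all but two $v\in\mathcal V$.
So the mean over $v$ of the squared multiplier is at most $C/R$. Apply Plancherel's theorem to
$\aa(p;x)$ restricted to $|p|\le2R^7$. This restriction changes $u_v$ by $O(R^{-1})$ on
$|p|\le R^7$. Integrating over $x$ and using \eqref{eq_stat}, we get
$$
R^{-1}\sum_{v\in\mathcal V}\|u_v(0;\,\cdot\,)\|_{L^2}^2\le C/R.
$$
By \eqref{eq_line} and \eqref{eq_stat}, the average in (a) is, up to $O(\ell^{-1/4})$, the mean
of $u_v(0;\phi_{v\ell}x)$ over $v$ plus an average of $\bar\aa$ over measure preserving images of
$x$. Step 2 and Markov's inequality give (a).

\emph{Step 4.} By \eqref{eq_line} and \eqref{eq_stat}, claim (b) follows if
$\|\sup_I|\Theta_I(p)-\Theta_I(0)|\|_{L^1}\lessapprox|p|$ for $|p|\le CR^{-2}$. The gradient of
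$\Theta_I$ is the wave of $Zg_J$ with the additional weight $\gamma(u)$. Partial integration in
$u$, \eqref{eq_stat} and \eqref{eq_RM} bound its supremum over $I$ by $\lessapprox1$ in $L^1$.
\end{proof}

\begin{Proposition}[Thin level sets]\label{prop_level}
There is an absolute constant $c_2>0$ with the following property. For $0<\beta<1/4$ and large
$J$, there is a set $\mathcal G\subset M\times[0,T]$ whose complement has measure at most
$J^{-20}T$, such that $|\mathcal L|\le CT^{1-c_2\beta}$ for every $x\in M$ and every measurable
set $\mathcal L\subset\{s:(x,s)\in\mathcal G\}$ satisfying
$$
|S_{[s,s']}g(x)|<c_2\ell^{1/2}\quad\hbox{for }s,s'\in\mathcal L,\ 0\le s'-s\le\ell,\
T^{1-2\beta}\le\ell\le T^{1-\beta}.
$$
\end{Proposition}

\begin{proof}
Let $j$ run over the $n\sim\beta J$ integers with $T^{1-2\beta}\le2^j\le T^{1-\beta}$. Let
$B_j(s)$ be the dyadic interval of length $2^j$ containing $s$. Let $\xi_j(x,s)$ be the value of
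$\aa$, with $\ell=2^j$, at $\phi_tx$, where $t$ is the left endpoint of $B_j(s)$. Let
$\mm_j(x,s)$ be the average of $\xi_j(x,\cdot\,)$ over $B_{j+r}(s)$.

For fixed $s$, $\mm_j$ is a function $\mm$ as in Lemma \ref{lem_active}, evaluated at the
$\mu$-distributed point $\phi_sx$. Represent this point as $x'\exp(aA)$, with $(x',a)$ uniform in
$M\times[0,1]$. Let $\mathcal F_j$ be generated by $x'$ and the dyadic interval of length
$R^44^{-j}$ containing $a$. The lemma shows that $\mathbb E[\mm_j|\mathcal F_j]\ge c_1$ outside
probability $R^{-c}$, and that $\mm_j$ is within $2/R$ of $\mathbb E[\mm_j|\mathcal F_{j+4r}]$ in
$L^1$. By \eqref{eq_azuma}, $\sum_j\mm_j\ge c_1n/2$ outside probability $\e^{-c\sqrt J}$.

Next fix $x$ and apply \eqref{eq_azuma} to the dyadic filtration in $s$, with lag $r$. This gives
$\sum_j\xi_j\ge c_1n/4$ outside probability $\e^{-c\sqrt J}$ in $(x,s)$. Then $\xi_j\ge c_1/8$ for
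at least $c_1n/8$ indices. By \eqref{eq_trunc} and \eqref{eq_RM}, replacing $g_J$ by $g$ changes
each $\xi_j(x,s)$ by at most $c_1/16$, outside probability $J^{-50}$.

Let $B^-$ and $B^+$ be the first and last subintervals of $B$ of length $\theta|B|$. Call $B$
\emph{active} if $|S_{[t,t']}g(x)|\ge\frac{c_1}{16}|B|^{1/2}$ for all $t\in B^-$ and $t'\in B^+$.
Let $\mathcal G$ be the set of $(x,s)$ for which at least $c_1n/8$ of the $B_j(s)$ are active. We
have shown that its complement has the required measure.

If $c_2\le c_1/16$, then $\mathcal L$ misses $B^-$ or $B^+$ for each active $B$. Choose one such
subinterval and call it the hole of $B$. Write $\theta=2^{-q}$ and fix a residue class of $j$
modulo $q$. Form the product, over the $j$ in this class with $B_j(s)$ active, of
$(1-\theta)^{-1}$ times the indicator that $s$ is not in the hole of $B_j(s)$. By successive
conditioning, this product has mean $1$ over $[0,T]$. At each point of $\mathcal L$, it is at least
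$(1-\theta)^{-c_1n/(8q)}$ for one of the $q$ classes. Hence
$|\mathcal L|\le qT(1-\theta)^{c_1n/(8q)}$.
\end{proof}

\section{Spectral analysis of time changes for abstract flows}\label{Sec_abstract}

Let $\alpha\in C^\infty(M)$ be positive. The flow $\widetilde\phi$ of $\alpha^{-1}W$ preserves
$\alpha\mu$ and is ergodic. We put $\U(s)F:=F\circ\widetilde\phi_s$ in $L^2(M,\alpha\mu)$. With
$\tau_t:=S_t\alpha$, one has $\widetilde\phi_{\tau_t(x)}(x)=\phi_t(x)$.

For $\varphi\in C_{\rm c}^\infty(\R)$, the function $\widehat{\varphi\nu}$ is the convolution of
$\widehat\nu$ with a Schwartz function. Change the time variable in this convolution to $t$. For
bounded $F,F'$ and $T/2\le|s|\le2T$ we obtain
\begin{equation}\label{eq_osc}
\widehat{\varphi\nu}_{F,F'}(s)=\frac1{2\pi}\iiint\varphi(\lambda)\zeta(t/T)\,
\e^{i\lambda(s-\tau_t)}\,(\alpha F)\circ\phi_t\;\overline{\alpha F'}\,\d\mu\,\d t\,\d\lambda+O(T^{-3}).
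\end{equation}
Here $\zeta$ is a smooth cutoff supported in $C_0^{-1}\le|t|\le C_0$, and $C_0$ depends only on
$\alpha$. We call $t$ \emph{admissible} if $C_0^{-1}T\le|t|\le C_0T$.

We first construct the test functions used for the multiplicity. By Lemma \ref{lem_L2},
$$
\mathcal R:=\{h\in C^\infty(M):Zh=Wv\hbox{ for some }v\in L^2\}=\{h:\sigma(Zh)=0\}
$$
is a closed subspace of $C^\infty(M)$.

\begin{Lemma}\label{lem_plaques}
Let $\T\subset G$ be a torus, possibly trivial, which centralises $W$ and $Y$. There is a family of
$\T$-invariant functions which satisfies the hypothesis of Lemma \ref{lem_criterion}(b), and whose
derivatives of each order $\ge0$ along $Y,Z$ are uniformly bounded. Moreover, if $Z\notin\R W$, then
$\mathcal R$ has infinite codimension.
\end{Lemma}

\begin{proof}
Let $S$ be the connected subgroup generated by $W,Y,Z$ and $\T$. It is solvable, so its orbits have
positive codimension. Near a principal orbit $x_0\T$, choose a $\T$-invariant foliated chart for the
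orbits of $S$, with transverse coordinate $y$. The level sets of $y$ are called plaques. Let $b\ge0$
be a nonzero smooth $\T$-invariant function supported very close to $x_0\T$. Fix $t_1>0$ so small
that orbit segments of length $t_1$ issued from $\supp b$ stay in the chart.

We claim that for almost every $x$, and all $t$ with $x,\phi_tx\in\supp b$, the points $x$ and
$\phi_tx$ lie in the same plaque if and only if $|t|\le t_1$. Indeed, suppose they lie in the same
plaque and write $x=\Gamma k$. Then $k\exp(tW)=\gamma ks$, with $\gamma\in\Gamma$ and $s\in S$ close
to $\T$. So $k^{-1}\gamma k\in S$. Let $\pi$ be the adjoint representation on $\g/\mathfrak r$. If
$\pi(\gamma)\ne1$, its conjugates generate a nonsolvable group. The analytic condition that
$\pi(k^{-1}\gamma k)$ lies in the Zariski closure of $\pi(S)$ then holds only for a null set of $k$.
So we may assume $\pi(\gamma)=1$, and $\pi(\exp tW)$ is close to $\pi(\T)$. By Assumption
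\ref{ass_flow}(i), $t\mapsto\pi(\exp tW)$ is proper and meets $\pi(\T)$ only at $t=0$. This proves the
claim if $\supp b$ is small enough.

Partition the range of $y$ into small dyadic cubes, and let $b_i$ be the restriction of $b$ to the
$i$-th cube. Put $F:=\sum_i\epsilon_ib_i$, with independent random signs $\epsilon_i$. As the mesh tends
to zero, the claim shows that
$$
\mathbb E\,\widehat\nu_{F,F}(s)\to c_*(s):=\int(b\circ\widetilde\phi_s)\,b\,
\mathbf 1_{\{\tau_{-t_1}\le s\le\tau_{t_1}\}}\,\alpha\,\d\mu.
$$
The variance of $\widehat\nu_{F,F}(s)$ is at most
$$
2\sum_{i,j}|\langle\U(s)b_i,b_j\rangle|^2\le2\|b\|^2\max_j\|b_j\|^2\to0.
$$
The same bound holds for $\mathbb E|\widehat\nu_{F,F'}(s)|^2$ if $F'$ is an independent copy of $F$.
The function $c_*$ has compact support and is positive near $0$. Suitable realisations of $n$
independent copies give the first statement.

For the second, take $\T$ trivial and repeat the computation for $\langle(ZF_i)\circ\phi_t,ZF_j\rangle$.
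By Lemma \ref{lem_L2}(a) and dominated convergence, the Gram matrix of $ZF_1,\dots,ZF_n$ for the form
$\sigma^2$ tends to $\sigma_0^2$ times the identity. Here $\sigma_0$ is the norm of the $Z$-derivative
of the integral of $b$ along the local orbits of $\phi$. That integral is a nonzero compactly supported
function on the local orbit space, and $Z$ is transverse to $W$. So $\sigma_0>0$. Smoothing the signs in
$y$ changes the $F_i$ arbitrarily little for $|\cdot|$. We get $n$ smooth functions that are independent
modulo $\mathcal R$.
\end{proof}

We turn to the stationary points of the phase $\tau_t$. Let $c_2$ be as in Proposition
\ref{prop_level}, and fix an integer $K>\max(2,4/c_2)$. Put
$$
P(\rho):=\{\exp(zZ+yY/T):|z|,|y|\le\rho\}.
$$
The symbol $D$ denotes a word in the vector fields $Z$ and $Y/T$, and $|D|$ its length. These two fields
span a Lie algebra whose structure constants are bounded uniformly in $T$.

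\begin{Proposition}[No stationary points]\label{prop_phase}
Let $\alpha\notin\mathcal R$. For large $J$ there is a set $\mathcal B\subset M$ with
$\mu(\mathcal B)\le CJ^{-20}$ and the following property. If $t$ is admissible and both $x$ and $\phi_tx$
belong to $(M\setminus\mathcal B)P(T^{-1/8})$, then
$$
|Z\tau_t(x)|+|T^{-1}Y\tau_t(x)|\ge T^{2/5}/2,\qquad
|D\tau_t(x)|\lessapprox T^{1/2}\quad(1\le|D|\le20).
$$
\end{Proposition}

\begin{proof}
For $n\ge1$, a polynomial $q(v)$ and $|t|\le(C_0+2)T$, we set
$$
\mathsf M_n[q](x,t):=T^{-1/2}\int_0^tq(u/T)\,(Z^n\alpha)(\phi_ux)\,\d u,\qquad
\mathsf m_n:=\max_{0\le i\le n}|\mathsf M_n[v^i]|.
$$
By \eqref{eq_push}, a word $D$ of length $k\ge1$ with $i$ letters $Y/T$ satisfies
\begin{equation}\label{eq_words}
D\mathsf M_n[q]=\mathsf M_{n+k}[v^iq]+O(T^{-1/2}),\qquad
T^{-1/2}D\tau_t=\mathsf M_k[v^i]+O(T^{-1/2}).
\end{equation}
We also have the symmetry
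\begin{equation}\label{eq_sym}
\mathsf M_n[q](x,t)=-\mathsf M_n[q(\,\cdot+t/T)](\phi_tx,-t).
\end{equation}

\emph{Step 1: upper bounds.} Let $\mathcal H(x)$ be the supremum of
$\langle t\rangle^{-1/2}|S_tZ^n\alpha(x)|$ over $1\le n\le K+20$ and $|t|\le(C_0+2)T$. Call $x$
\emph{tame} if $\mathcal H\le J^{12}$ on $xP(1)$. Lemma \ref{lem_L2}(a) and \eqref{eq_RM} give
$\|\mathcal H\|_{L^2}\le CJ^{3/2}$. The same bound holds for the supremum of $\mathcal H$ over $xP(1)$, by
the Sobolev inequality on $P(2)$ and \eqref{eq_push}. So the points that are not tame have measure at most
$CJ^{-20}$. If $x$ is tame, partial integration gives $\mathsf m_n\lessapprox1$ on $xP(1)$ for
$n\le K+20$.

\emph{Step 2: nondegenerate points are rare.} Put $\delta_n:=T^{-10^{-n}}$. For $1\le n<K$, let
$\mathcal S_n$ be the set of tame $x$ for which some admissible $t$ satisfies
$$
\mathcal H(\phi_tx)\le J^{12},\qquad\mathsf m_n(x,t)\le J\delta_n,\qquad
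\max_{0\le i\le n}\big|\mathsf M_{n+1}[(v-t/T)v^i](x,t)\big|\ge\delta_{n+1}.
$$
Put $\Psi_{t,i}:=\mathsf M_n[(v-t/T)v^i](\,\cdot\,,t)$. For $x,t$ as above, \eqref{eq_words} provides
$i\le n-1$ and $D\in\{Z,Y/T\}$ with $|D\Psi_{t,i}(x)|\ge\delta_{n+1}/2$. Let $h:=\delta_n^{2/3}$, and choose
$t_0\in hT\mathbb Z$ with $|t-t_0|\le hT$. The bound on $\mathcal H(\phi_tx)$ controls the integrals between
$t$ and $t_0$, where the weight $v-t_0/T$ is at most $h$. Therefore
$$
|\Psi_{t_0,i}(x)|\lessapprox\delta_n+h^{3/2}=2\delta_n,\qquad|D\Psi_{t_0,i}(x)|\ge\delta_{n+1}/4.
$$
Near tame points, $|D^2\Psi_{t_0,i}|\lessapprox1$. So on any $D$-orbit segment of length
$J^{-C}\delta_{n+1}$, the tame points satisfying these two bounds occupy a length
$\lessapprox\delta_n/\delta_{n+1}$. They thus have measure $\lessapprox\delta_n/\delta_{n+1}^2$. Summing over
$t_0$, $i$ and $D$, we get
$$
\mu(\mathcal S_n)\lessapprox h^{-1}\delta_n\delta_{n+1}^{-2}=\delta_n^{2/15}.
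$$

\emph{Step 3: flat points are rare.} Let $\mathcal E$ be the set of $x$ such that
$\mathsf m_K(x,t)\le J\delta_K$ for some admissible $t$. Put $\beta:=10^{-K}/2$ and $h:=T^{-2\beta/K}$, so
that $h^K=\delta_K=T^{-2\beta}$. Fix a tame $x$ and $t_0\in hT\mathbb Z$, and let $\mathcal G$ be as in
Proposition \ref{prop_level}. Let $\mathcal L$ be the set of $s$ with $(x,s)\in\mathcal G$ for which some
admissible $t$ satisfies $\mathsf m_K(\phi_sx,t)\le J\delta_K$ and $|s+t-t_0|\le hT$.

Consider the function $u\mapsto((u-t_0)/T)^Kg(\phi_ux)$. For $s\in\mathcal L$, its integral from $s$ to $s+t$
is $\lessapprox\delta_KT^{1/2}$. Its integral from $s+t$ to $t_0$ is $\lessapprox h^KT^{1/2}$. So its integral
between two points $s,s'\in\mathcal L$ is $\lessapprox T^{1/2-2\beta}$. At $s$, the weight $((u-t_0)/T)^K$ has
modulus bounded below. If $0\le s'-s\le\ell$ and $T^{1-2\beta}\le\ell\le T^{1-\beta}$, partial integration gives
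$$
|S_{[s,s']}g(x)|\lessapprox T^{1/2-2\beta}+(\ell/T)\,T^{1/2}\le2T^{-\beta/2}\ell^{1/2}.
$$
Proposition \ref{prop_level} yields $|\mathcal L|\le CT^{1-c_2\beta}$. There are at most $C/h$ relevant values
of $t_0$, and $2/K<c_2/2$. Since $\mu(\mathcal E)=T^{-1}\int|\{s\in[0,T]:\phi_sx\in\mathcal E\}|\,\d\mu(x)$, we
get $\mu(\mathcal E)\le CJ^{-20}$.

\emph{Step 4: conclusion.} Let $\mathcal B$ be the union of $\mathcal E$, the $\mathcal S_n$, and the set of
points that are not tame. Let $x,t$ be as in the statement, with $x\in x_1P(T^{-1/8})$,
$\phi_tx\in x_2P(T^{-1/8})$ and $x_1,x_2\notin\mathcal B$. The upper bounds follow from Step 1. By
\eqref{eq_push}, $\phi_tx_1\in x_2P(1)$ and $\phi_{-t}x_2\in x_1P(1)$, so $\mathcal H\le J^{12}$ at these two
points. Passing from $x$ to $x_1$, or from $\phi_tx$ to $x_2$, changes the moments of order at most $K$ by
$\lessapprox T^{-1/8}$, which is much smaller than $\delta_1$.

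If the lower bound fails, then $\mathsf m_1(x,t)\le\delta_1$. Suppose that $\mathsf m_n(x,t)\le C\delta_n$ for
some $n<K$. Since $x_1\notin\mathcal S_n$, we have $|\mathsf M_{n+1}[q](x,t)|\le C\delta_{n+1}$ for the
polynomials $q$ of degree at most $n+1$, with bounded coefficients, that vanish at $t/T$. Since
$x_2\notin\mathcal S_n$, \eqref{eq_sym} gives the same for those that vanish at $0$. As $|t|/T\ge C_0^{-1}$, it
follows that $\mathsf m_{n+1}(x,t)\le C\delta_{n+1}$. By induction $\mathsf m_K(x,t)\le C\delta_K$. Hence
$x_1\in\mathcal E$, a contradiction.
\end{proof}

The next lemma covers a situation in which the shear is linear. Its mechanism is that of
\cite{Mar77,FU12,Tie12}.

\begin{Lemma}\label{lem_torus}
Suppose that $Z=W-E$, where the closure of $\exp(\R E)$ is a torus $\T$, possibly trivial, which centralises $W$
and $Y$. Let $\alpha$ be $\T$-invariant with mean $1$. Then $\U$ has countable Lebesgue spectrum in the
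orthocomplement of its eigenfunctions. Every eigenvalue is of the form $\chi(E)$, with $\chi$ a weight of $\T$.
\end{Lemma}

\begin{proof}
Let $\mathcal F$ be a set of functions of weight $\chi$, so that $EF=i\omega F$ with $\omega=\chi(E)$. Assume that
their derivatives of each order $\ge0$ along $Y,Z$ are uniformly bounded. We show that $\mathcal F$ is regular on
$\R\setminus\{\omega\}$.

Let $\mathcal Y:=Y-t\partial_t$, a vector field on $M\times\R$ with constant divergence. By \eqref{eq_push},
$\mathcal Y(\e^{-i\omega t}h\circ\phi_t)=\e^{-i\omega t}(Yh)\circ\phi_t$ for $h$ of weight $\chi$, and
$\mathcal YS_th=S_t(Yh-h)$ for $\T$-invariant $h$. So the phase $\vartheta:=\omega t-\lambda\tau_t$ satisfies
$$
\mathcal Y\vartheta=(\lambda-\omega)t+\lambda S_t(\alpha-1-Y\alpha),\qquad\mathcal Y^k\vartheta=O(T)
\quad(|t|\le2C_0T).
$$
Fix $\epsilon>0$. By Assumption \ref{ass_flow}(ii), $|S_t(\alpha-1-Y\alpha)|\le\epsilon T$ for all $|t|\le2C_0T$,
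outside a set of measure $CT^{-c}$. Mollify the indicator of the good set along $Y$, at a small fixed scale. This
gives $\eta_J:M\to[0,1]$ with bounded $Y$-derivatives and $\int(1-\eta_J)\,\d\mu\le CT^{-c}$. On the support of
$\eta_J$, the same estimate holds with $2\epsilon$ for admissible $t$. For $\epsilon$ small, we thus have
$|\mathcal Y\vartheta|\ge cT$ there when $\lambda\in\supp\varphi$. Repeated integration by parts along $\mathcal Y$
in \eqref{eq_osc} proves regularity, with $F_J=F$ and $F_J'=\eta_JF'$.

The weight spaces are invariant under $\U$. By Lemma \ref{lem_criterion}(a), the spectrum in each of them is
absolutely continuous outside the point $\chi(E)$. Lemmas \ref{lem_plaques} and \ref{lem_criterion}(b), used in the
weight $0$, give infinite multiplicity almost everywhere.
\end{proof}

\begin{Theorem}[Spectral properties of the time change]\label{thm_abstract}
Let $W$ satisfy Assumption \ref{ass_flow}, let $Z,Y,A$ satisfy \eqref{eq_chain} with $Z\ne0$, and let
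$\alpha\in C^\infty(M)$ be positive.
\begin{enumerate}
\item[(a)] If $Z\alpha$ is not an $L^2$-coboundary for $\phi$, then the flow of $\alpha^{-1}W$ has countable
Lebesgue spectrum in the orthocomplement of the constants. If $Z\notin\R W$, this condition only excludes a closed
subspace of $C^\infty(M)$ of infinite codimension.
\item[(b)] If $Z\in\R W$, the same conclusion holds for every $\alpha$.
\end{enumerate}
\end{Theorem}

\begin{proof}
For (b), rescale so that $Z=W$ and $\int\alpha\,\d\mu=1$. Then apply Lemma \ref{lem_torus} with $E=0$, and use
ergodicity.

For (a), let $\mathcal B$ be as in Proposition \ref{prop_phase}. Let $\eta_J$ be the convolution of the indicator
of $M\setminus\mathcal B$ with a smooth probability density on $P(T^{-1/8}/2)$, obtained by rescaling a fixed bump.
Then
$$
0\le\eta_J\le1,\qquad\|1-\eta_J\|_{L^2}\le CJ^{-10},\qquad|D\eta_J|\le CT^{|D|/8}.
$$
Let $\mathcal F$ be a set of functions whose derivatives of each order $\ge0$ along $Y,Z$ are uniformly bounded. Put
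$F_J:=\eta_JF$ and $F_J':=\eta_JF'$. By \eqref{eq_push}, the amplitude
$(\alpha F_J)\circ\phi_t\,\overline{\alpha F_J'}$ has $D$-derivatives $O(T^{|D|/8})$ for admissible $t$. Proposition
\ref{prop_phase} applies wherever the amplitude or one of these derivatives is nonzero.

Let $\varphi\in C^\infty_{\rm c}(\R\setminus\{0\})$. In \eqref{eq_osc}, integrate by parts over $M$ along the vector
field
$$
\frac{(Z\tau_t)Z+T^{-2}(Y\tau_t)Y}{(Z\tau_t)^2+T^{-2}(Y\tau_t)^2}\,.
$$
Each integration gains a factor $CT^{1/8-2/5}$. Sixteen of them give
$|\widehat{\varphi\nu}_{F_J,F_J'}(s)|\le CT^{-3}$ for $T/2\le|s|\le2T$. Hence $\mathcal F$ is regular on
$\R\setminus\{0\}$.

Smooth functions are dense, so by Lemma \ref{lem_criterion}(a) the spectrum is absolutely continuous outside $0$. By
ergodicity, the eigenspace of $0$ consists of the constants. Lemmas \ref{lem_plaques} and \ref{lem_criterion}(b) give
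infinite multiplicity almost everywhere, and Lemma \ref{lem_plaques} gives the codimension.
\end{proof}

\section{Spectral analysis of time changes on semisimple quotients}\label{Sec_semisimple}

Let $G_1$ be a connected semisimple Lie group with finite centre and without compact factors, and let $\Gamma_1$ be an
irreducible cocompact lattice. We take $M:=(\Gamma_1\backslash G_1)\times\T^d$ with $d\ge0$. Let $W=(W_1,w)$, where
$W_1$ is not semisimple and, if $d\ge1$, the vector $w\in\R^d$ is Diophantine.

Write $W=U+H+E$ for the Jordan decomposition into commuting nilpotent, hyperbolic and elliptic parts, with $w$ included
in $E$. Then $U\ne0$, and the entropy is zero exactly when $H=0$. The closure of $\exp(\R E)$ is a torus $\T$. We call $E$
\emph{Diophantine} if $|\chi(E)|\ge c|\chi|^{-C}$ for all nonzero weights $\chi$ of $\T$. This is automatic if
$\dim\T\le1$, and it holds for almost every element of the Lie algebra of a torus.

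For $d=0$, the setting includes every ergodic homogeneous flow of zero entropy on $\Gamma_1\backslash G_1$. For
$G_1={\sf PSL}(2;\R)$, $d=1$ and $W=(U,1)$, the time changes are the smooth special flows over the horocycle map.

By the Jacobson--Morozov theorem, $U$ lies in a copy of $\mathfrak{sl}_2(\R)$ commuting with $H$ and $E$. Choose $Y,A$ in
it with $[Y,U]=U$ and $[A,U]=2Y$. Then \eqref{eq_chain} holds with $Z=U$.

Assumption \ref{ass_flow}(i) is clear, and we check (ii). The lattice $\Gamma_1$ has a strong spectral gap
\cite{KS09,KM99}. Consequently, if $h,h'$ have zero mean on $\Gamma_1\backslash G_1$, then
$|\langle h(\,\cdot\,\exp tU),h'\rangle|$ is at most $C\langle t\rangle^{-c}$ times Sobolev norms of $h$ and $h'$ along the
copy of $\mathfrak{sl}_2(\R)$. The flow of $H+E$ preserves these norms, so the correlations for $\phi$ obey the same
bound. Functions on $\T^d$ are handled by the Diophantine condition on $w$. This gives (ii).

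\begin{Theorem}\label{thm_main}
Let $M$ and $W=U+H+E$ be as above, and let $\alpha\in C^\infty(M)$ be positive.
\begin{enumerate}
\item[(a)] The flow of $\alpha^{-1}W$ has countable Lebesgue spectrum in the orthocomplement of the constants if $W=U$, or
if $U\alpha$ is not an $L^2$-coboundary for $\phi$. For $W\ne U$, the latter holds outside a closed subspace of infinite
codimension.
\item[(b)] Suppose that $H=0$ and that $E$ is Diophantine. Then, for every $\alpha$, the flow of $\alpha^{-1}W$ has
countable Lebesgue spectrum in the orthocomplement of its eigenfunctions, and its eigenvalues form a finitely generated
group. In particular, weak mixing of the time change implies countable Lebesgue spectrum.
\end{enumerate}
\end{Theorem}

\begin{proof}
Part (a) is Theorem \ref{thm_abstract}. For (b), we may assume that $\int\alpha\,\d\mu=1$ and, by (a), that
$\sigma(U\alpha)=0$. Decompose $\alpha=\sum_\chi\alpha_\chi$ into weight components for $\T$. Since $\T$ commutes with $\phi$
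and $U$, we have $\sigma(U\alpha_\chi)=0$ for each $\chi$. By Lemma \ref{lem_L2}(b), $U\alpha_\chi=Wv_\chi$ with
$\|v_\chi\|_{L^2}\le C\|\alpha_\chi\|_{m+2}$. Thus
$$
i\chi(E)\,\alpha_\chi=(W-U)\alpha_\chi=W(\alpha_\chi-v_\chi).
$$
The norms $\|\alpha_\chi\|_{m+2}$ decay faster than any power of $|\chi|$, and $E$ is Diophantine. So
$\sum_{\chi\ne0}(\alpha_\chi-v_\chi)/(i\chi(E))$ converges in $L^2$, and $\alpha-\alpha_0$ is an $L^2$-coboundary. Cohomologous
functions define isomorphic time changes \cite[Sec.~9]{Kat03}. The function $\alpha_0$ is positive, smooth and
$\T$-invariant, so Lemma \ref{lem_torus} applies to it. By ergodicity the eigenvalues form a group, and this group lies in
the finitely generated group of the numbers $\chi(E)$.
\end{proof}

For $d\ge1$, eigenvalues do occur in (b), already for $\alpha=1$. The Diophantine conditions cannot be dropped when $d\ge2$.
Indeed, a smooth time change of a Liouville linear flow on $\T^2$ can have singular continuous spectrum (see the introduction
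of \cite{FFK21}), and it is a factor of a time change of the corresponding flow on $M$.

\end{document}
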